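\documentclass[a4paper,oneside,11pt]{article}
\usepackage{amsmath,amsthm,amssymb,geometry,enumitem,hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\numberwithin{equation}{section}

\newcommand{\bbH}{\mathbb H}
\newcommand{\bbT}{\mathbb T}
\newcommand{\bbD}{\mathbb D}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbE}{\mathbb E}
\newcommand{\cW}{\mathcal W}
\newcommand{\cH}{\mathcal H}
\newcommand{\cC}{\mathcal C}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\s}{\mathbf s}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm i}
\newcommand{\SLE}{\mathrm{SLE}}

\title{Conformal invariance in an open region of the phase diagram of the loop $O(n)$ model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The loop $O(n)$ model on the hexagonal lattice has a loop weight $n$ and an edge weight $x$. For $0<n\le 2$ and every $x$ above Nienhuis' critical point, its interfaces are conjectured to converge to $\SLE_\kappa$ with $\kappa=4\pi/\arccos(-n/2)$.

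We prove this conjecture for $1\le n\le 1+\delta$ and $1-\delta\le x\le 1/\sqrt n$, where $\delta>0$ is a small constant. We also find the limit of the connection probabilities between four boundary points. This establishes conformal invariance on a set of parameters with non-empty interior, on which $\kappa$ varies continuously with $n$ and does not depend on $x$.

The proof shows that the parafermionic observable becomes holomorphic at large scales, although it satisfies no exact Cauchy--Riemann relation at these parameters. It combines: (i) a degeneracy of a $3\times3$ matrix of link patterns, valid for all $x$; (ii) a Liouville theorem for martingales of three radial $\SLE_6$ curves; and (iii) an induction on scales based on the defect representation behind the XOR trick.
\end{abstract}

\section{Introduction}

Let $\bbH$ be the hexagonal lattice and $\bbT$ its dual. A \emph{domain} $U$ is the part of $\bbH$ enclosed by a simple cycle of $\bbT$. Fix a set $\mathbf u$ consisting of an even number of edge midpoints, called \emph{sources}. Sources on the cycle are called \emph{marks}, and we allow at most one source in the interior. A \emph{configuration} is a set $\omega$ of half-edges of $U$ in which the sources have degree one and all other vertices and midpoints have even degree. It consists of disjoint loops and of paths that link the sources in pairs. The loop $O(n)$ measure is
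\[
\bbP_U^{\mathbf u}(\omega)=\frac{n^{\ell(\omega)}x^{|\omega|}}{Z_U^{\mathbf u}},
\]
where $\ell(\omega)$ counts the loops and $|\omega|$ is half the number of half-edges. When $\mathbf u$ consists of two marks, the path between them is the \emph{interface}.

\smallskip
{\bf Background.} Nienhuis \cite{Nie} predicted that, for $0<n\le2$, the model is critical on the whole half-line $x\ge x_c(n)=1/\sqrt{2+\sqrt{2-n}}$, and that all $x>x_c(n)$ give the same behaviour. In the form given by Kager--Nienhuis \cite[Section 5.6]{KN} and Smirnov \cite[Conjecture 3]{Smi06}, the interface should converge for every $x>x_c(n)$ to $\SLE_\kappa$, where
\begin{equation}\label{eq:kappa}
\kappa=\frac{4\pi}{\arccos(-n/2)}.
\end{equation}
Smirnov's theorem on percolation \cite{Smi01,CN} is the case $n=x=1$. On the curve $x=x_c(n)$, the analogous statement is known for the critical Ising model \cite{CDHKS}. Both proofs rest on exact discrete holomorphicity.

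On larger sets of parameters, the known results concern the size of the loops. Duminil-Copin, Glazman, Peled and Spinka \cite{DGPS} found a monotone spin representation for $n\ge1$, $nx^2\le1$, and proved that loops are macroscopic at $x_c(n)$ for $n\in[1,2]$. Crawford, Glazman, Harel and Peled \cite{CGHP} used the XOR trick to prove Russo--Seymour--Welsh (RSW) estimates in the region
\begin{equation}\label{eq:regime}
1\le n\le 1+\delta,\qquad 1-\delta\le x\le 1/\sqrt n .
\end{equation}
Glazman and Lammers \cite{GL} treated $n=2$, $x\in[1/\sqrt2,1]$. Glazman, Harel and Zelesko \cite{GHZ} then found infinitely many loops around every face throughout $[1,2]\times[1/\sqrt2,1]$.

Recent preprints announce $\SLE$ limits for the critical random-cluster model on $\mathbb Z^2$ \cite{OA1}, Cardy's formula for Voronoi percolation \cite{OA2}, and a Gaussian free field limit on the segment $n=2$, $x\in[1/\sqrt2,1]$ \cite{OA3}. For $n=1$ and $x_c(1)<x<1$, Feng \cite{Feng} describes a heuristic route to Cardy's formula and announces a proof. We use none of these. To our knowledge, no scaling limit has been identified at any point with $1<n<2$ and $x>x_c(n)$.

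\smallskip
{\bf Results.} We prove the conjecture in a region of the form \eqref{eq:regime}.

\begin{thm}\label{thm:sle}
There exists $\delta>0$ such that the following holds for all $(n,x)$ satisfying \eqref{eq:regime}. Let $\Omega$ be a Jordan domain with distinct boundary points $a,b$. Let $U_r$ be domains with marks $a_r,b_r$ such that, as $r\to\infty$, the curves $\partial U_r/r$ converge uniformly to $\partial\Omega$ and $(a_r/r,b_r/r)\to(a,b)$. Then the interface of $\bbP^{a_r,b_r}_{U_r}$, scaled by $1/r$, converges in law to chordal $\SLE_\kappa$ in $(\Omega;a,b)$, with $\kappa$ given by \eqref{eq:kappa}. The topology is that of uniform convergence up to reparametrisation.
\end{thm}

Theorem~\ref{thm:sle} is deduced from a generalisation of Cardy's formula. Place the origin at a vertex $o$ of $\bbH$. For a domain $U\ni o$, viewed as a polygon, let $\varphi_U:\bbD\to U$ be the conformal map with $\varphi_U(0)=o$ and $R(U):=\varphi_U'(0)>0$.

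\begin{thm}\label{thm:cross}
Let $(n,x)$ and $\kappa$ be as in Theorem~\ref{thm:sle}. Consider a sequence of domains with $R(U)\to\infty$ and with marks $u_1,\dots,u_4$ in counterclockwise order. Assume that the points $\varphi_U^{-1}(u_j)$ converge to a M\"obius image of $(0,\chi,1,\infty)$, where $0<\chi<1$. Then
\[
\bbP_U^{u_1,u_2,u_3,u_4}(u_2\text{ is linked to }u_3)\longrightarrow\frac{\cZ(\chi)}{\cZ(\chi)+\cZ(1-\chi)},
\]
where $\cZ(\chi)=\chi^{2/\kappa}(1-\chi)^{1-6/\kappa}\,{}_2F_1(\tfrac4\kappa,1-\tfrac4\kappa;\tfrac8\kappa;\chi)$.
\end{thm}

This formula was predicted in \cite{BBK}, and its continuum counterpart was proved in \cite{MW}. Our argument is perturbative and gives no explicit value of $\delta$. It does not cover $n<1$ or $x>1/\sqrt n$, and we do not treat the convergence of the full collection of loops.

\smallskip
{\bf Notation.} Set $\tau=e^{2\pi\ii/3}$ and $\sigma=3/\kappa-1/2$, so that $\sigma\to0$ as $n\to1$. We always assume \eqref{eq:regime}, and we decrease $\delta$ finitely many times. Constants $c,C$ do not depend on $(n,x)$. The \emph{percolation limit} refers to any sequence along which the scale $r$ tends to infinity and $(n,x)\to(1,1)$.

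Faces of $\bbH$ are identified with vertices of $\bbT$. Let $D_r$ be the smallest domain containing the disc $B(o,r)$. The annulus $A(y;l,Ml)$ has \emph{ratio} $M$, and $l$ is always larger than a fixed constant $l_0$. A \emph{half-annulus} of ratio $M$ is a set $\varphi_U(\{w\in\overline\bbD: t<|w-\xi|<Mt\})$ with $|\xi|=1$ and $Mt\le\frac12$. Statements about half-annuli are meant for $R(U)$ large enough given $t$ and $M$. A \emph{crossing} of an annulus or half-annulus is a subpath of $\omega$ in it that joins its two ends. We write $\eps(M)$ for any quantity that tends to $0$ as $M\to\infty$, uniformly in everything else.

A \emph{state} $S$ is a domain $U\supset D_1$ with one mark $u_0$ or three marks $u_0,u_1,u_2$. We write $u_j=\varphi_U(e^{\ii\theta_j})$, with $\theta_0\in[0,2\pi)$ and $\theta_0<\theta_1<\theta_2<\theta_0+2\pi$. The state is \emph{at scale $r$} if $U\supset D_r$ and $R(U)=O(r)$. Let $z_0,z_1,z_2$ be the midpoints around $o$, in counterclockwise order. Let $\bbP_S$ be the measure on pairs $(k,\omega)$, where $\omega$ has the marks and $z_k$ as sources, with weights $n^{\ell(\omega)}x^{|\omega|}$. The paths traced from the marks are called \emph{legs}.

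A \emph{continuum state} is a pair $\s=(\varphi,\theta)$. Here $\varphi$ is univalent on $\bbD$, with $\varphi(0)=0$ and $R(\s):=\varphi'(0)>0$, and $\theta_0\le\theta_1\le\theta_2\le\theta_0+2\pi$ are defined up to a common multiple of $2\pi$. The state is \emph{degenerate} if one of the three gaps between the angles vanishes. We use locally uniform convergence of $\varphi$, so the sets $\{c\le R\le C\}$ are compact. A three-mark state defines the continuum state $S/r=(\varphi_U/r,\theta)$.

\subsection{Outline of the main tool: holomorphicity without a local identity}

The parafermionic observable $F(z)$ of \cite{Smi06,DS} sums configurations with an interior source $z$, weighted by $e^{-\ii\sigma\cdot\mathrm{winding}}$. We use it with three marks, as Khristoforov and Smirnov \cite{KhS} do for percolation. Its discrete derivative $\sum_k\tau^kF(z_k)$ vanishes only for special values of $x$. We show instead that, at distance $r$ from the boundary, this derivative is smaller than $F$ by a factor $r^{-1-c}$. This suffices for holomorphicity in the limit.

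To prove the bound, we reveal the configuration from the outside in. Five paths cross an annulus of ratio $M$ with probability at most $M^{-1-c}$, so only one or three paths matter. The dependence on the way three paths are linked splits into three Fourier modes. Near $n=x=1$ they behave as follows.
\begin{itemize}[itemsep=1pt]
\item The constant mode is negligible, by mixing and rotational symmetry.
\item The second mode decays faster than $1/M$. This is a statement about $\SLE_6$, which we prove as a Liouville theorem.
\item The third mode would decay only like $1/M$. However, its coefficient is $\frac13(n+2\cos\frac{4\pi}\kappa)=0$, whatever the value of $x$.
\end{itemize}
The last item is where $n$ determines $\kappa$. It is an instance of the reducibility of standard modules of the affine Temperley--Lieb algebra \cite{GrL}.

To use $\SLE_6$ at scale $r$, we must know that the model is close to percolation at that scale. This follows from approximate holomorphicity at the same scale, and so from the bound at slightly smaller scales. We close this induction by compactness, in the spirit of Avellaneda and Lin \cite{AL}. The idea of controlling the failure of holomorphicity by cancellations between three-arm events goes back to Beffara \cite{Bef}.

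Finally, the ratio of the two surviving observables maps $U$ onto a circular triangle with angles $\pi(8/\kappa-1)$. Both theorems follow from this.

\section{A priori estimates}

\subsection{Input from the spin representation}

Give a $\pm$ colouring of faces the weight $n^{k^++k^-}x^{\#\text{domain walls}}$, where $k^\pm$ is the number of clusters of colour $\pm$. For $n\ge1$ and $nx^2\le1$ these weights satisfy the FKG lattice condition \cite{DGPS}. This remains true when some $-$ faces are wired together. Indeed, the second difference of $k^\pm$ at two faces is at least $-1$. It is non-negative if the faces are not adjacent or have a common neighbour of colour $\pm$. For adjacent faces the edge weights contribute a factor $x^{-2}\ge n$.

We also use \cite[Corollary 1.1]{CGHP}. It states that, in the region \eqref{eq:regime} and under any boundary condition without sources, a lattice annulus of ratio two contains a loop around its hole with probability at least $c$.

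An interior source destroys monotonicity, since a $+$ cluster can then be joined to a $-$ cluster around the source. The next lemma shows that the usual bounds survive.

\begin{lem}\label{lem:rsw}
Let $Q$ be an annulus or half-annulus of ratio $M$. Let $\cW\subset Q$ be a set of interior faces of $U$, none of which borders a source. Condition $\bbP_U^{\mathbf u}$ on $\omega$ being obtained from a given configuration by XOR with hexagons of $\cW$. Assume that $\omega$ is represented by a colouring of $\cW$ and its neighbours in which all neighbours in $Q\setminus\cW$ are $+$. Then a $-$ path in $\cW$ crosses $Q$ with probability at most $CM^{-c}$ for an annulus, and at most $\eps(M)$ for a half-annulus.
\end{lem}

\begin{proof}
Let $Q$ be an annulus. Let $\mu$ be the spin measure on all faces of $Q$ with $-$ on both sides, and let $\mu'$ have $+$ in the hole instead. The loop measure on $Q$ with empty boundary conditions is a mixture of $\mu$ and $\mu'$. It has three loops around the hole, except with probability $CM^{-c}$. So under one of the two measures, with the same bound, a $+$ circuit surrounds a $-$ circuit. Conditioning on the innermost $-$ circuit and using monotonicity gives $\mu(-\text{ crossing})\le CM^{-c}$.

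Consider the complex of triangles of $\bbT$ with a corner in $\cW$. Let $\nu$ be the spin measure on it in which the faces outside $Q$ are $-$ and wired, and those in $Q\setminus\cW$ are $+$. By Euler's formula, $k^+-k^-$ is a sum of local terms up to a constant and a bounded error. Hence $\nu$ has bounded density with respect to $\mu(\,\cdot\mid +\text{ on }Q\setminus\cW)$, and it satisfies the same bound.

In each of our measures, the conditional odds that a face is $+$ equal a local factor times $n^{c^--c^+}$. Here $c^\pm$ is the number of distinct clusters among its $\pm$ neighbours once the face is removed. For $\bbP_U^{\mathbf u}$, clusters are the components of the complement of $\omega$, whose number is $\ell(\omega)$ plus a constant. Fix the colouring of $\cW$ and a face not adjacent to the complement of $Q$. Two $+$ neighbours that are connected for $\nu$ are connected for $\bbP_U^{\mathbf u}$. Two $-$ neighbours that are connected for $\bbP_U^{\mathbf u}$ are either connected in $\cW$ or both connected to the complement of $Q$, so they are connected for $\nu$. Thus the odds of $+$ are at least those under $\nu$. By Holley's coupling, our measure dominates $\nu$ conditioned to be $-$ next to the complement of $Q$. This proves the first case, after shrinking $Q$ by $O(1)$.

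Now let $Q$ be a half-annulus, and call a curve in $Q$ a cut if it separates the two ends. Let $d$ be the infimum of the diameters of cuts, and fix a cut of diameter at most $2d$ and a point $y$ on it. If the ends are joined in $Q\cap B(y,Ld)$, every cut has length at least $d$ in $B(y,(L+1)d)$. The extremal length of the cuts is then at least $1/(\pi(L+1)^2)$, while it is at most $\pi/\log M$. So the ends are not joined when $L=c\sqrt{\log M}$. By Beurling's estimate, curves joining the ends have diameter at least of order $R(U)$, so we may replace $d$ by $\max(d,l_0)$. Hence one end cannot be reached from the cut within $Q\cap B(y,Ld)$. Apply the first case to $A(y;3d,Ld/2)$ and to the faces of $\cW$ that can be reached from the cut within this ball, on the side of that end.
\end{proof}

\begin{lem}\label{lem:cross}
Let $Q\subset U$ be an annulus or half-annulus of ratio $M$ containing no source, and let $N$ be the number of its crossings. Under any conditioning outside $Q$, the probability that $N\ge2m$ is at most $(CM^{-c})^m$ for an annulus and $\eps(M)^m$ for a half-annulus.
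\end{lem}

\begin{proof}
The parity of $N$ is determined by the sources. Reveal the paths that start on the inner end, in order, each until it leaves $Q$. Whenever an even number of crossings remains to be found, they lie in an unexplored region whose boundary in $Q$ has a single colour. A further crossing requires a path of the other colour, so Lemma~\ref{lem:rsw} applies.
\end{proof}

Covering a circle by small annuli, we see that the number of crossings of an annulus of ratio two has bounded moments of all orders.

\subsection{Defects and mixing}

We use the representation of \cite[Section 4.1]{CGHP}. Colour each loop blue with probability $(n-1)/n$, and colour the other loops and all paths red. Block each vacant internal edge with probability $1-x$. The joint weight is proportional to
\begin{equation}\label{eq:defect}
(n-1)^{\#\text{blue loops}}\,(1/x-1)^{\#\text{blocked edges}}\;\mathbf 1_{\{\text{red, blue and blocked edges are disjoint}\}}.
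\end{equation}
Blue and blocked edges are \emph{defects}. Their dual edges group the faces into \emph{defect clusters}.

\begin{lem}\label{lem:sparse}
Take independent samples of two loop $O(n)$ measures and superimpose their defects.
\begin{enumerate}[label=(\roman*),itemsep=1pt]
\item The dual edges cross $A(y;l,2l)$ with probability at most $C(n-x)$. If both domains contain $B(y,8l)$, this also holds under any conditioning outside that ball.
\item They cross an annulus of ratio $M$, or a half-annulus of ratio $M$ of a common domain, with probability at most $\eps(M)$.
\end{enumerate}
\end{lem}

\begin{proof}
First consider measures without sources on vertex sets with connected complement. This class is preserved by revealing loops from the outside in. By monotonicity, some loop crosses a given annulus of ratio $M$ with probability at most $CM^{-c}$. Revealing the crossing loops one at a time, and then covering, shows that the expected number of loops crossing an annulus of ratio two is bounded.

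Let $p(l)$ be the supremum of the probability in (i) over this class. We use a recursion as in \cite{Gou}. A crossing at scale $100l$ contains crossings of two distant annuli $A(y_1;l,2l)$ and $A(y_2;l,2l)$, chosen among a bounded number. In both samples, reveal everything outside $B(y_2,4l)$ and all loops that leave this ball. This determines the first crossing. The second either uses a revealed blue loop, which has probability at most $C(n-1)$, or is made of the remaining defects. Hence
\[
p(100l)\le Cp(l)^2+C(n-1).
\]
Since $p(l)\le C(n-x)$ for $l\le100l_0$, we get (i) for small $\delta$. The same revealing, applied to $m$ concentric annuli separated by ratios $L$, bounds the probability of crossing all of them by $2^{-m}+CmL^{-c}$. This gives (ii) for annuli. By the proof of Lemma~\ref{lem:rsw}, crossing a half-annulus requires crossing a fixed annulus of large ratio.

For measures with sources, first reveal the paths, which are red. Under conditioning, also reveal the loops that leave $B(y,4l)$. By Lemma~\ref{lem:cross}, a blue one among them reaches $B(y,2l)$ with probability at most $C(n-1)$.
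\end{proof}

\begin{lem}\label{lem:mix}
The following hold, with errors measured in total variation.
\begin{enumerate}[label=(M\arabic*),itemsep=1pt]
\item Fix a connected compact subset $K$ of a simply connected open set $O$, and let $U\supset rO$. In the percolation limit, changing $U$, the marks or a conditioning outside $rO$ changes the law of $\omega$ and of its colouring on $rK$ by $o(1)$. Moving the interior source within $rK$ changes the law outside $rO$ by $o(1)$. The law of the defects at macroscopic distance from the source and the boundary is, up to $o(1)$, the same as without sources.
\item Changing the sources behind the inner end of a half-annulus of ratio $M$ changes the law beyond its outer end by $\eps(M)$. The configurations in these two regions are independent up to $\eps(M)$.
\item If $z,z'\in B(y,l)$ are midpoints and $B(y,20l)\subset U$, then moving the interior source from $z$ to $z'$ changes the partition function by a bounded factor.
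\end{enumerate}
\end{lem}

\begin{proof}
Write the red configuration as the XOR of a fixed reference configuration, which has the given sources, with the domain walls of \emph{red spins} that are $+$ on the boundary. The weight \eqref{eq:defect} is a product over defect clusters, and each factor involves only the red spins of its own cluster.

We use the exchange argument of \cite{vdB}. Take independent samples of the two measures, with references that agree in the region where the measures do. Let $\cC$ be the set of faces joined by the superimposed defects to the region that we observe. On the event that $\cC$ stays where the measures agree, exchanging the two samples on $\cC$ is a measure-preserving involution. So is flipping the red spins on $\cC$, which is the XOR trick; this lets us match the colourings as well. Lemma~\ref{lem:sparse} now gives (M1) and (M2), where for independence we take two samples of the same measure. For the last claim in (M1), note that a cluster that does not surround the source has the same weight, summed over its spins, with or without the source. We may therefore exchange the defects alone.

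For (M3), suppose that a lattice symmetry exchanges $z$ and $z'$, and let $U'$ be the image of $U$ with its marks. Exchange two samples on the cluster of a path from $z$ to $z'$, together with their sources. This gives $Z_U^zZ_{U'}^{z'}\asymp Z_U^{z'}Z_{U'}^{z}$, that is, $(Z_U^z)^2\asymp(Z_U^{z'})^2$. Such a symmetry exists when the two edges are parallel or adjacent, and the general case takes two steps.
\end{proof}

\subsection{Five crossings}

\begin{prop}\label{prop:arms}
There is $\gamma>1$ with the following property. Fix $\rho\in(0,1)$. In the percolation limit, under $\bbP_S$ with any conditioning outside $D_{4r}\subset U$, the annulus $A(o;\rho r,r)$ has five crossings with probability at most $C\rho^\gamma+o(1)$.

If $n=x=1$, the same bound holds for the event that there are three crossings and a fourth path of $\bbH$, disjoint from them, across the annulus.
\end{prop}

\begin{proof}
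We first bound the probability of four crossings in a large domain without sources, following van den Berg and Nolin \cite{vdBN}, who build on arguments of Garban and Cerf. Let $G$ be the number of $+$ clusters of $B(o,4r)$ that join $B(o,2r)$ to the boundary circle. It has a bounded second moment and is decreasing in the colours in $B(o,3r/2)$.

Take $m\asymp\rho^{-2}$ points $y_i\in B(o,r)$ such that the balls $B_i=B(y_i,3\rho r)$ are disjoint. Let $T_i$ be the centred indicator of a $+$ circuit in $A(y_i;\rho r,2\rho r)$. By (M1), its conditional mean given the outside of $B_i$ is $o(1)$. Let $\pi_i^+$ be the probability that two clusters counted by $G$ meet $B(y_i,\rho r)$. A $+$ circuit merges such clusters. A monotone coupling inside $B_i$ therefore gives $-\bbE[GT_i]\ge c\pi_i^+-o(1)$.

Let $I_i$ indicate that a $+$ path from $\partial B(o,4r)$ arrives next to $B_i$, so that $\bbE I_i\le C\rho^c$. The variable $G(1-I_i)$ is determined outside $B_i$, whence $\bbE[GT_i]=\bbE[GT_iI_i]+o(1)$. For $i\neq j$, split the event $I_iI_j=1$ according to whether $B_i$ can be reached while avoiding $B_j$. The first part is determined outside $B_j$ and the second outside $B_i$. So $\bbE[T_iI_iT_jI_j]=o(1)$, and Cauchy--Schwarz gives
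\[
\sum_i\pi_i^+\le C\sqrt{m\rho^c}+o(1).
\]
The same holds for the colour $-$. Four crossings of $A(y_i;\rho r/2,6r)$ produce two distinct clusters of one of the two colours, and by (M1) their probability does not depend on $i$ up to $o(1)$. This probability is thus at most $C\rho^{1+c/2}+o(1)$.

Let $N$ be the number of crossings of $A'=A(o;2\rho r,r/2)$ in the model without sources. It is even and has bounded moments. H\"older's inequality gives $\bbE\binom N3\le C\rho^\gamma+o(1)$ for some $\gamma>1$.

We transfer this bound by colour switching, as in \cite{ADA}. By Lemma~\ref{lem:sparse}, we may assume that the defect clusters meeting $B(o,r)$ have diameter below $\rho r/10$. In particular, all crossings are red. Call a triple $\Gamma$ of disjoint paths across $A'$ \emph{admissible} if the edges dual to $\Gamma$ and to the defects contain no circuit around $o$ in $A(o;\rho r,r)$. On either event of the proposition there is an admissible red triple, because the fourth path meets every such circuit.

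Given the defects, the red spins are determined by one fair sign per cluster. The event that $\Gamma$ is red is a system of parity constraints on these signs. For admissible $\Gamma$, no cycle of constraints surrounds the source. So the event has the same probability as in the model without sources and with the same defects. Summing over $\Gamma$ and using the last claim of (M1) bounds our probability by $\bbE\binom N3+o(1)$.
\end{proof}

\subsection{Perturbing the boundary}

Let $S$ have three marks and let $D\subset U$ be a domain containing $D_1$. The \emph{pattern} $\Pi$ records which boundary edges of $D$ are occupied, and how they are linked outside $D$ to each other and to the marks. We set $\Pi=\dagger$ if only one leg reaches $D$.

\begin{prop}\label{prop:stab}
In the percolation limit, let $S/r$ and $S'/r$ converge to the same $\s$, and let $D=D_{R(\s)r/8}$. Then the laws of $\Pi$ under $\bbP_S$ and $\bbP_{S'}$ are at total variation distance $o(1)$. If $\s$ is degenerate, then $\Pi=\dagger$ with probability $1-o(1)$.
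\end{prop}

\begin{proof}
If $\s$ is degenerate, then by Lemma~\ref{lem:cross} two marks are linked within a small half-disc with high probability. Assume that $\s$ is not degenerate. We measure distances in $\bbD$ and fix $\eps\ll\eps_1\ll\eps_2\ll1$.

Let $K$ be a domain, common to $S$ and $S'$, whose boundary converges to the circle of radius $1-\eps$. Join it to the marks by three paths of $\bbH$ that converge to radial segments. They cut $U\setminus K$ into three sectors. Prolong one of these paths radially to the interior source. XOR with it turns $\omega$ into the domain walls of a colouring, in which the three boundary arcs have fixed colours. Let $\tilde\omega$ be the configuration obtained by giving all faces of each sector the colour of its arc. Its pattern is a function of the colouring of $K$, so by (M1) it has asymptotically the same law for $S$ and $S'$. It suffices to show that $\omega$ and $\tilde\omega$ have the same pattern with high probability. We recolour in two steps.

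\emph{Away from the marks.} Consider one sector, say of colour $+$, and let $L$ be its part at distance at least $\eps_1$ from the marks. We may assume that each face of $L$ is joined to the arc within $L$ by a path of diameter at most $3\eps$. Let $H$ be a domain approximating the $\eps_1/2$-neighbourhood of $L$ in $U$. Its boundary consists of a piece of the arc and a crosscut.

The way $\omega$ pairs the boundary edges of $H$ is determined by the $+$ connections in $H$ between boundary faces. Recolouring $L$ changes these only if a $+$ cluster from the crosscut touches $L$ but not the arc. In that case, some path of $\omega$ from the crosscut touches $L$ and returns to the crosscut, separating its $+$ side from the arc.

Fix the starting edge of this path and reveal the path until it first touches $L$. Join its tip to the arc by a short segment in $L$. The path and the segment split $H$ into two parts, and the path has to end in the part on its $+$ side. This requires a $-$ path in that part across the half-annulus around the tip with radii $10\eps$ and $\eps_1/4$. Within the half-annulus, that part is bounded by $+$ faces only. By Lemma~\ref{lem:rsw}, the conditional probability tends to $0$ with $\eps$. Covering $L$ by half-discs and using Lemma~\ref{lem:cross}, the expected number of starting edges whose path reaches $L$ is bounded in terms of $\eps_1$ alone. A union bound completes this step.

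\emph{Near a mark.} By Lemma~\ref{lem:cross}, with high probability $\omega$ has exactly one crossing of the half-annulus with radii $4\eps_1$ and $\eps_2$. Then a path of faces joins its two sides with a single change of colour. Such a path still exists after the first step: keep the part between the last visit to one recoloured layer and the next visit to the other, and extend it through the layers. All faces that remain to be recoloured near the mark lie behind this path. The only occupied edge that it crosses stays linked to the mark, so the pattern does not change.
\end{proof}

\section{The observable}

\subsection{Definition and the missing mode}

The inward normal at the mark $u_j$ has direction $\vartheta_j=\theta_j+\arg\varphi_U'(e^{\ii\theta_j})+\pi$, where the branch of the argument vanishes at $0$. Under $\bbP_S$, let $u_j$ be the mark linked to $z_k$, and let $\mathrm{wind}$ be the total turning of the path from $u_j$ to $z_k$. For $d\in\{0,1,2\}$ and $\lambda\in\mathbb C^3$, set
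\[
X(d,\lambda)=\tau^{dk}\,\lambda_j\,e^{-\ii\sigma(\vartheta_j+\mathrm{wind})}.
\]
For a one-mark state $V$ we take $\lambda_0=1$ and write $Y_d(V)$ for the expectation.

The three \emph{modes} $\lambda^0,\lambda^+,\lambda^-$ are the vectors $(\zeta^j)_j$ with $\zeta$ equal to
\[
\zeta_0=e^{2\pi\ii\sigma/3},\qquad\zeta_+=\tau\zeta_0,\qquad\zeta_-=\bar\tau\zeta_0 .
\]
Extend the indices to $\mathbb Z$ by $u_{j+3}=u_j$ and $\vartheta_{j+3}=\vartheta_j+2\pi$. Then $\zeta^je^{-\ii\sigma\vartheta_j}$ depends only on $j$ modulo $3$.

We condition on the outer part of a configuration by \emph{peeling} from $r$ to $\rho r$; compare the faces of \cite{GPS}. Start with $D_{r/4}$, and regard its occupied boundary edges as marks. While some mark is attached to a vertex outside $D_{\rho r}$, take the first such vertex in a fixed order, reveal its edges, delete it, and keep the component of $o$. The result is a domain $V$ at scale $\rho r$ with an odd number of marks. It depends only on $\omega$ in $D_{r/4}$, and its marks are the ends of disjoint crossings of $A(o;2\rho r,r/5)$. So $V$ has more than one mark with probability at most $C\rho^c$. In the percolation limit, it has more than three with probability at most $C\rho^\gamma+o(1)$.

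\begin{lem}\label{lem:null}
For some integer $J$, the conditional expectation of $X(d,\lambda)$ given $\omega$ outside $V$ is $e^{-2\pi\ii\sigma J}$ times the following quantity.
\begin{enumerate}[label=(\roman*),itemsep=1pt]
\item If $V$ has one mark, linked to $u_j$, it is $\lambda_jY_d(V)$.
\item If $V$ has three marks, linked to the three marks of $S$ and labelled accordingly, it is $\bbE_V[X(d,\lambda)]$.
\item If $V$ has three marks, with $v_0$ linked to $u_j$ and $v_1$ linked to $v_2$, it is
\[
t\lambda_j\big(c_0\,\bbE_V[X(d,\lambda^0)]+c_+\,\bbE_V[X(d,\lambda^+)]\big),
\]
where $t\in[1/n,1]$, and $(c_0,c_+)\to(1,0)$ as $n\to1$.
\end{enumerate}
If $S$ is at scale $r$ and $\rho$ is fixed, then $J$ is tight under $\bbP_S$ as $r\to\infty$.
\end{lem}

\begin{proof}
Transport the directions $\vartheta_j$ along the legs to the marks of $V$. A simple closed curve turns by $\pm2\pi$, so the results differ from the directions $\vartheta_j^V$ by a common multiple $2\pi J$. The Markov property gives (i) and (ii).

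In case (iii) there are three possibilities inside $V$. If $z_k$ is linked to $v_0$, then $v_1$ and $v_2$ lie on a loop, which has weight $n$. If $z_k$ is linked to $v_2$, the path enters at $v_0$, leaves at $v_1$ in direction $\vartheta_1^V-\pi$, and enters again in direction $\vartheta^V_2$. Symmetrically, if $z_k$ is linked to $v_1=v_{-2}$, the path enters again in direction $\vartheta^V_{-2}$. So the indices $-2,0,2$ receive the coefficients $1,n,1$. In the expansion of this vector in the three modes, the mode $\zeta$ has coefficient $(n+\zeta^2+\zeta^{-2})/3$. By \eqref{eq:kappa},
\[
n+\zeta_-^2+\zeta_-^{-2}=n+2\cos\frac{4\pi(1-\sigma)}3=n+2\cos\frac{4\pi}\kappa=0 .
\]
The factor $t$ is the ratio of the partition functions without and with the weight of the extra loop.

For tightness, prolong the leg by the hyperbolic geodesic of $V$ from its tip to $o$. Then $2\pi J$ is, up to $O(1)$, the change of $\arg\varphi_U^{-1}$ along the resulting simple curve. The geodesic has length $O(\rho r)$ by the Gehring--Hayman theorem, so by Koebe's estimates it contributes $O(1)$. In $\bbD$, take a radial segment from $\varphi_U^{-1}(D_{\rho r})$ to a boundary point far from the marks. Cover it by the holes of finitely many small annuli and half-annuli of large ratio. Every full turn of the leg crosses one of them, so Lemma~\ref{lem:cross} applies.
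\end{proof}

\subsection{The leading order}

For fixed $\sigma\ne0$, the winding causes cancellations at every scale. We now check that they are mild. Let $g_d(r)$ be the supremum of
\begin{equation}\label{eq:cond}
\big|\bbE_S[X(d,\lambda)\mid\omega\text{ outside }D_r]\big|
\end{equation}
over states with $U\supset D_r$, outer configurations, and vectors with $|\lambda_j|\le1$. It is non-increasing and at most $1$. Let $m(r)=Y_0(D_r)$, for a fixed choice of mark.

\begin{lem}\label{lem:lead}
There is $a>0$ such that, for every $\eps>0$, if $\delta$ is small enough then for all $r\ge1$
\[
g_1(r),\,g_2(r)\le Cr^{-a},\qquad g_0(r)\le2|m(r)|,\qquad |m(r)|\ge\tfrac12r^{-\eps}.
\]
In the percolation limit, for $S$ at scale $r$ and $|\lambda_j|\le1$,
\begin{equation}\label{eq:lead}
\bbE_S[X(0,\lambda)]=m(r)\big(\bbE_S[\lambda_j]+o(1)\big).
\end{equation}
\end{lem}

\begin{proof}
Fix a small $\rho$, and let $\eta=C\rho^c$. For $r$ large and $(n,x)$ close to $(1,1)$, peeling gives
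\begin{align}
g_d(r)&\le\sup_V|Y_d(V)|+\eta\,g_d(\rho r),\label{eq:g1}\\
|Y_d(S)-Y_d(S')|&\le\eta\,g_d(\rho r).\label{eq:g2}
\end{align}
Here $V$ ranges over one-mark states at scale $\rho r$, and $S,S'$ are one-mark states at scale $r$. For \eqref{eq:g2} we used that $e^{-2\pi\ii\sigma J}\to1$ in probability and that, by (M1), the peeled domain has asymptotically the same law for $S$ and $S'$.

Rotating a state by $2\pi/3$ multiplies $Y_d$ by $\tau^d(1+O(\sigma))$. For $d\ne0$, the two inequalities therefore give $g_d(r)\le C\eta\,g_d(\rho^2r)$, which proves the first bound.

For $d=0$, we show by induction that $g_0(r)\le2|m(r)|$ and $|m(r)/m(\rho r)-1|\le3\eta$. For bounded $r$ this holds because $m(r)\to1$ as $\sigma\to0$. If it holds up to scale $\rho r$, then \eqref{eq:g2} gives
\[
|Y_0(V)-m(\rho r)|\le2\eta|m(\rho^2r)|\le3\eta|m(\rho r)|
\]
for all $V$ at scales between $\rho r$ and $r$. This and \eqref{eq:g1} complete the induction. Since $\eta$ is arbitrarily small, we obtain the lower bound on $|m|$. We also obtain $Y_0(V)=m(r)(1+o(1))$ in the percolation limit, for $V$ at any scale comparable to $r$. One more peeling gives \eqref{eq:lead}.
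\end{proof}

\subsection{Convergence to a conformal map}

Let $f(r)$ be the supremum of \eqref{eq:cond} for $d=1$, where now $S$ has one mark, or has three marks and $\lambda\in\{\lambda^0,\lambda^+\}$. The next proposition is the main estimate of the paper. It is proved in Section~\ref{sec:key}.

\begin{prop}\label{prop:key}
There exist $\alpha>1$ and $\delta>0$ such that $f(r)\le r^{-\alpha}$ for all integers $r\ge1$ and all $(n,x)$ satisfying \eqref{eq:regime}.
\end{prop}

The exponent $\alpha$ is an absolute constant, fixed in \eqref{eq:alpha}. We will need the consequences of this bound within its own proof. We therefore state them for sequences with $r\to\infty$, along which $(n,x)$ converges and
\begin{equation}\label{eq:H}
f(\rho r)=O(r^{-\alpha})\quad\text{for every fixed }\rho>0.
\end{equation}

For a three-mark state and a midpoint $z$, let $F_0(z)$ and $F_+(z)$ be the sums of
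\[
n^{\ell(\omega)}x^{|\omega|}\,\zeta^j\,e^{-\ii\sigma(\vartheta_j+\mathrm{wind})}
\]
over configurations with interior source $z$, for $\zeta=\zeta_0$ and $\zeta=\zeta_+$. For a vertex $v$, set
\[
\Phi(v)=\sum_{z\sim v}F_+(z)\Big/\sum_{z\sim v}F_0(z).
\]
Write $\bbP^v_S$ for the analogue of $\bbP_S$ with $v$ in place of $o$, and $Z_v$ for its partition function. By the symmetries of $\bbH$, all our estimates apply to $\bbP^v_S$.

Let $q=e^{-4\pi\ii\sigma/3}$ and $T(t)=(1+\tau qt)/(1+qt)$. The three circular arcs $\tau^jT([0,\infty])$ bound a triangle $\Delta$ with vertices $\tau^j$. Since $T'(0)=q(\tau-1)$, each arc leaves its chord outwards at the angle $4\pi\sigma/3$. The angles of $\Delta$ are therefore
\begin{equation}\label{eq:angle}
\frac\pi3+\frac{8\pi\sigma}3=\pi p,\qquad p:=\frac8\kappa-1 .
\end{equation}
Let $\Psi(\cdot\,;\theta):\bbD\to\Delta$ be the conformal map with $\Psi(e^{\ii\theta_j};\theta)=\tau^j$.

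\begin{prop}\label{prop:ratio}
Assume \eqref{eq:H}, and let $S/r$ converge to a non-degenerate $(\varphi,\theta)$. Then $\Phi\circ\varphi_U\to\Psi(\cdot\,;\theta)$ locally uniformly, with $\Delta$ defined by the limiting value of $n$.

Moreover, let $u$ be a fourth mark between $u_j$ and $u_{j+1}$, with $\varphi_U^{-1}(u)$ converging to a point $\xi$ of the open arc. Let $P_i$ be the probability that $u$ is linked to $u_i$ in the model with these four marks. Then $\tau^jT(P_{j+1}/P_j)\to\Psi(\xi;\theta)$.
\end{prop}

\begin{proof}
\emph{Interior.} Let $F$ be $F_0$ or $F_+$ divided by $Z_o|m(r)|$. We work on compact subsets of $\varphi(\bbD)$, scaled by $r$. There $Z_v\asymp Z_o$ by (M3). By Lemma~\ref{lem:lead} and \eqref{eq:H}, $F$ is bounded, and the normalised $F_0$ is bounded away from $0$. For the same reasons, there is $c>0$ such that
\[
\Big|\sum_{z\sim v}(z-v)F(z)\Big|\le r^{-1-c},\qquad|F(z)-F(z')|\le r^{-c}\quad(z,z'\sim v).
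\]
Multiply the first sum by a smooth test function $h(v)$ and sum by parts. Since $\sum_{z\sim v}(z-v)^2=0$, we get
\[
\Big|\sum_zF(z)\,\bar\partial h(z)\Big|\le C\sum_z\big(r^{-1-c}|h|+r^{-c}|\nabla h|+|\nabla^2h|\big).
\]
Take for $h$ the Cauchy kernel with pole at $y$, mollified at scale $r^{c/2}$ and cut off at scale $r$. The right side tends to $0$, and $F$ is asymptotically constant at the scale of the mollifier. So $F(y)$ is given by the Cauchy--Pompeiu integral over the cut-off region, up to an error that tends to $0$ uniformly. Hence, along a subsequence, $\Phi\circ\varphi_U$ converges locally uniformly to a holomorphic function $\Phi_\infty$.

\emph{Boundary.} Let $w$ be close to $\xi\in\partial\bbD$. Let $v$ be the vertex nearest to $\varphi_U(w)$, and let $r'$ be half its distance to $\partial U$. By Lemma~\ref{lem:lead}, $|\bbE^v_S[X(0,\lambda^0)]|\ge|m(r')|/2$, while conditional expectations given the outside of the $r'$-ball around $v$ are at most $2|m(r')|$. Thus $|\Phi_\infty|\le4$. Also, an event of small probability that is determined outside this ball has a small effect on $\Phi(v)$.

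If $\xi=e^{\ii\theta_j}$, then with high probability a half-annulus around $\xi$ has no crossing, and the source is linked to $u_j$. Hence $\Phi_\infty(w)\to\tau^j$ as $w\to\xi$.

Let $\xi$ lie in the open arc from $e^{\ii\theta_j}$ to $e^{\ii\theta_{j+1}}$. Take three consecutive half-annuli $Q_1,Q_2,Q_3$ of ratio $M$ around $\xi$, from the inside out, that separate the ball from the marks. Up to probability $\eps(M)$, both $Q_1$ and $Q_3$ have exactly one crossing. The source is then linked to $u_j$ or to $u_{j+1}$, and which of the two is determined beyond $Q_2$.

A simple path from $u_j$ to a point of this arc with inward normal $\vartheta$ arrives in direction $\vartheta-\pi$. A path from $u_{j+1}$ arrives in direction $\vartheta+\pi$. Apply this to the leg, stopped after it crosses $Q_1$ and then prolonged to the boundary. We find that $\vartheta_j+\mathrm{wind}=\Theta-\pi$ in the first case and $\vartheta_{j+1}+\mathrm{wind}=\Theta+\pi$ in the second, where $\Theta$ is determined behind $Q_2$. The conditional expectation of $e^{-\ii\sigma\Theta}$ given the outside of the ball is also determined behind $Q_2$. Applying (M2) in $Q_2$, we obtain for both modes
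\[
\bbE_S^v[X(0,\lambda)]=L\big(P_j\zeta^je^{\ii\pi\sigma}+P_{j+1}\zeta^{j+1}e^{-\ii\pi\sigma}\big)+O\big(\eps(M)|m(r')|\big).
\]
Here $L$ does not depend on the mode, and $|L|\ge c|m(r')|$ by the lower bound above. Therefore
\[
\Phi(v)=\tau^jT(P_{j+1}/P_j)+O(\eps(M)).
\]
So $\Phi_\infty$ approaches the $j$-th side of $\Delta$ along the $j$-th arc, and the vertices of $\Delta$ at the marks. The argument principle gives $\Phi_\infty=\Psi$. The last display then gives the second claim.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:sle} and~\ref{thm:cross}, given Proposition~\ref{prop:key}}

\begin{proof}[Proof of Theorem~\ref{thm:cross}]
Take $r=R(U)$ and pass to a convergent subsequence of states. Proposition~\ref{prop:key} gives \eqref{eq:H}. Apply Proposition~\ref{prop:ratio} with $u=u_2$, in the upper half-plane with the other marks at $0,1,\infty$. The odds that $u_2$ is linked to $u_3$ rather than to $u_1$ converge to $T^{-1}(\Psi(\chi))$.

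By \eqref{eq:angle}, this function maps the half-plane onto a circular triangle with all angles $\pi p$. It sends $0,\frac12,1$ to $0,1,\infty$, the middle value by symmetry. The functions $\cZ(\chi)$ and $\cZ(1-\chi)$ solve the same second-order Fuchsian equation, with exponent difference $p$ at each of $0,1,\infty$. By Schwarz's theory of triangle maps, their ratio is a M\"obius image of $T^{-1}\circ\Psi$. It takes the same values at $0,\frac12,1$, so the two functions coincide.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sle}]
By the Markov property and Lemma~\ref{lem:rsw}, after any stopping time the interface makes an unforced crossing of an annulus of large ratio with probability at most $\frac12$. By the theorem of Kemppainen and Smirnov \cite{KemS}, the interfaces are then tight, every subsequential limit is a Loewner curve, and the driving functions converge jointly with the curves. Map $(\Omega;a,b)$ to the upper half-plane with marked points $0,\infty$. Let $W_t$ and $g_t$ be the driving function and the Loewner maps of a limit, stopped when the curve leaves a half-disc of radius $L$.

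Fix $y>10L$ and a small $\eps>0$, and add two marks near $y$ and $y+\eps$. In the model with four marks, explore the path from $a$. The conditional probability that the new marks are not linked to each other is a martingale. By the Markov property and Theorem~\ref{thm:cross}, it equals $h(\chi_t)+o(1)$ uniformly, where
\[
\chi_t=\frac{g_t(y+\eps)-g_t(y)}{g_t(y+\eps)-W_t},\qquad h(\chi)\sim C\chi^p\quad(\chi\to0).
\]
The ratio $h(\chi_t)/h(\chi_0)$ is bounded uniformly in $\eps$. By (M2), the laws of the stopped path with two and with four marks differ by an amount that tends to $0$ with $\eps$. Letting $r\to\infty$ and then $\eps\to0$, we find that
\[
\Big(\frac{y\,g_t'(y)}{g_t(y)-W_t}\Big)^p=1+\frac{pW_t}y+\frac{p(p+1)W_t^2-8pt}{2y^2}+O(y^{-3})
\]
is a martingale for the limit of the interface. As $y$ and $L$ are arbitrarily large and $8/(p+1)=\kappa$, both $W_t$ and $W_t^2-\kappa t$ are continuous local martingales. L\'evy's theorem identifies the limit as $\SLE_\kappa$.
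\end{proof}

\section{Proof of Proposition~\ref{prop:key}}\label{sec:key}

\subsection{Growing a leg}

To \emph{grow leg $i$} of a three-mark state, repeat the peeling step at the $i$-th mark only. After each step, either three marks remain and keep their labels, or only one remains and the state is \emph{dead}.

In the continuum, the corresponding process is $\s^i_t=(\varphi\circ g_t^{-1},\theta(t))$. Here $g_t$ is the radial Loewner chain driven by $\theta_i(t)=\theta_i+\sqrt6B_t$, and
\[
d\theta_j=\cot\frac{\theta_j-\theta_i}2\,dt\qquad(j\ne i).
\]
The process is stopped when it becomes degenerate. Until then, $R(\s_t^i)=e^{-t}R(\s)$. Near $0$ and $2\pi$, the difference $\theta_j-\theta_i$ behaves like a Bessel process of dimension $5/3$. So the process is stopped within unit time with uniformly positive probability, and it survives until time $t$ with probability at most $Ce^{-\beta t}$, for some $\beta>0$. We fix
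\begin{equation}\label{eq:alpha}
1<\alpha<\min\{\gamma,\ 1+\beta,\ 5/3\}.
\end{equation}

\begin{lem}\label{lem:loewner}
In the percolation limit, assume \eqref{eq:H} and let $S/r\to\s$. Let $S_t$ be obtained by growing leg $i$ until the state is dead or its conformal radius drops below $e^{-t}R(U)$. Let $G$ be continuous and vanish on degenerate states, and set $G=0$ on dead ones. Then $\bbE_S[G(S_t/r)]\to\bbE[G(\s_t^i)]$.
\end{lem}

\begin{proof}
Suppose that some gap is at most $\eta$. By Lemma~\ref{lem:cross}, with probability close to one as $\eta\to0$, two marks are linked within a small half-disc. In every later state that is not dead, the boundary arc between them lies in this half-disc and has small harmonic measure, so $G$ is small. It therefore suffices to prove that the driving function converges up to the first time a gap equals $\eta$. By Beurling's estimate, it makes no difference in the limit whether we delete the triangles along the leg or only the curve itself.

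Since $n\to1$, the triangle $\Delta$ is equilateral. Proposition~\ref{prop:ratio} and \eqref{eq:lead} give
\[
\bbE^v_S[\tau^j]=\Psi(\varphi_U^{-1}(v);\theta)+o(1).
\]
By compactness, this holds uniformly over the states under consideration and over $|v|\le e^{-t}R(U)/20$. The left side is a martingale when the leg is grown under $\bbP_S^v$. By (M1), it is a martingale up to $o(1)$ under $\bbP_S$.

We conclude as in \cite[Section 3]{LSW}. Run the leg until the time increment $\Delta t$ reaches $\eps^2$ or $|\Delta\theta_i|$ reaches $\eps$. By Cardy's equation, $\Psi(g_t(w);\theta(t))$ is a local martingale for $\SLE_6$. So Taylor's formula gives its increment as
\[
\partial_{\theta_i}\Psi\cdot\Delta\theta_i+\tfrac12\partial_{\theta_i}^2\Psi\cdot\big((\Delta\theta_i)^2-6\Delta t\big)+O(\eps^3).
\]
The two coefficients are linearly independent holomorphic functions of $w$, since their singularities at $e^{\ii\theta_i}$ have different orders. Hence $\Delta\theta_i$ and $(\Delta\theta_i)^2-6\Delta t$ have conditional means $O(\eps^3)+o(1)$. The Skorokhod embedding argument of \cite[Section 3.3]{LSW} turns these two estimates into convergence of the driving function to $\theta_i+\sqrt6B$.
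\end{proof}

For $n=x=1$ we have $f\equiv0$, so \eqref{eq:H} holds. Indeed, group the pairs $(k,\omega)$ in triples that differ only in the half-edges at $o$. Each triple contributes zero. This is clear for $\lambda^0$ and for one mark, and for $\lambda^+$ it is the discrete holomorphicity lemma of \cite{KhS}.

\subsection{A Liouville theorem for $\SLE_6$}

In this subsection we consider continuum states with $\varphi(\bbD)\subset\bbD$. For a function $b$ of such states, set
\[
\|b\|_t=\sup_{R(\s)\le t}R(\s)^\alpha|b(\s)|,\qquad\|b\|=\|b\|_1 .
\]
Let $\cH$ be the space of continuous functions with $\|b\|<\infty$ that vanish on degenerate states and satisfy $b(\s)=\bbE[b(\s_t^i)]$ for all $\s,i,t$.

\begin{prop}\label{prop:liouville}
Let $b\in\cH$. Suppose that $b$ is multiplied by $\tau$ when the state is rotated by $2\pi/3$, and by $\bar\tau$ when $\theta$ is replaced by $(\theta_1,\theta_2,\theta_0+2\pi)$. Then $b=0$.
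\end{prop}

We first show that all elements of $\cH$ share a modulus of continuity. We then use the action of conformal maps to show that they do not depend on the shape of the domain.

\begin{lem}\label{lem:unif}
For every $\eps>0$ the following holds. If $R=R(\s)$ and the states $\s/R$ and $\s'/R$ are close enough, depending only on $\eps$, then
\[
|b(\s)-b(\s')|\le\eps R^{-\alpha}\|b\|_R\qquad\text{for all }b\in\cH.
\]
\end{lem}

\begin{proof}
Take $n=x=1$ and lattice states with $S/r\to\s$ and $S'/r\to\s'$. Fix a small $\rho$. Grow the three legs in turn until they reach $D_{\rho Rr}$, and call the resulting states $V$ and $V'$. Apply Lemma~\ref{lem:loewner} before and after each of the three stages, with the current leg grown down to conformal radius $\rho Rr/2$. This shows that a stage changes the expectation of $b$ by $o(1)$. Hence $\bbE[b(V/r)]\to b(\s)$, and likewise for $\s'$.

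By Proposition~\ref{prop:stab} and compactness, if the states are close enough we can couple the two models so that, except with probability $\rho^\gamma$, they have the same pattern outside $D=D_{Rr/8}$. If this pattern is $\dagger$, both $V$ and $V'$ are dead. Otherwise we let the configurations agree in $D$, and then the legs agree in $D$. In this case the states are both dead or equal, unless $V$ has three marks and reaches the boundary of $D$. That requires three crossings and a fourth path disjoint from them. By Proposition~\ref{prop:arms}, it has probability at most $C\rho^\gamma+o(1)$. Therefore
\[
|b(\s)-b(\s')|\le C\rho^\gamma(\rho R)^{-\alpha}\|b\|_R ,
\]
and the claim follows because $\gamma>\alpha$.
\end{proof}

\begin{lem}\label{lem:cov}
Every $b\in\cH$ depends only on $R(\s)$ and $\theta$.
\end{lem}

\begin{proof}
For univalent $\psi:\bbD\to\bbD$ with $\psi(0)=0$ and $\psi'(0)>0$, set $C_\psi b(\varphi,\theta)=b(\psi\circ\varphi,\theta)$. This operator maps $\cH$ to itself, with norm at most $\psi'(0)^{-\alpha}$. We write $C_t$ when $\psi(z)=tz$.

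\emph{Step 1: a Lipschitz bound.} If $\psi'(0)$ is close to $1$, then $\psi(z)/z$ is close to $1$ locally uniformly. So Lemma~\ref{lem:unif} provides $\eta>0$ such that $\|C_\psi-I\|\le\frac12$ whenever $\psi'(0)\ge1-\eta$. This applies to the first $N=\lfloor\eta/(1-\psi'(0))\rfloor$ iterates of $\psi$. The average of $C_\psi^l$ over $0\le l<N$ is thus within $\frac12$ of $I$. Since $C_\psi^N-I=\sum_{l<N}C_\psi^l(C_\psi-I)$, we obtain
\begin{equation}\label{eq:lip}
\|C_\psi-I\|\le1/N\le C(1-\psi'(0)).
\end{equation}

\emph{Step 2: small domains.} Fix $\varphi$, let $R=\varphi'(0)$, and set $e=C_\varphi b-C_Rb\in\cH$. For small $\rho$, let $t=(1-\rho)^2$ and $\psi(z)=t\varphi(\rho z)/(R\rho)$. By the growth theorem $\psi$ maps $\bbD$ into itself, and $\psi'(0)=t$. We have $C_\rho e=(C_\psi-C_t)C_{R\rho/t}b$. By \eqref{eq:lip},
\[
\|C_\rho e\|\le C'\rho^{1-\alpha},
\]
where $C'$ denotes constants that depend on $b$ and $\varphi$.

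\emph{Step 3: all domains.} Choose $t_0<1$ so that Lemma~\ref{lem:unif} applies with $\eps=\frac12$ to every state $\s=(\phi,\theta)$ and its truncation $\s'=(\phi(t_0\,\cdot),\theta)$. With $K=(1-t_0)^{-2}$, the domain of $\s'$ lies in the disc of radius $KR(\s)$. If $R(\s)\le\rho/K$, Step 2 gives $|e(\s')|\le C'\rho R(\s)^{-\alpha}$. Hence
\[
\|e\|_{\rho/K}\le C'\rho+\tfrac12\|e\|_{\rho/K},
\]
so that $|e(\s)|\le C'R(\s)^{1-\alpha}$ for all $\s$. The martingale property now gives
\[
|e(\s)|\le C'R(\s)^{1-\alpha}\exp\big((\alpha-1-\beta)t\big)\qquad\text{for all }t>0 .
\]
By \eqref{eq:alpha}, $e=0$. Evaluating at $(\mathrm{id},\theta)$ yields $b(\varphi,\theta)=b(R\cdot\mathrm{id},\theta)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:liouville}]
By Lemma~\ref{lem:cov}, $b=u(\log R,\theta)$ with $|u(t,\theta)|\le Ce^{-\alpha t}$ for $t\le0$. Grow the three legs alternately, for short equal times. As these times tend to $0$, the angles converge, until a gap vanishes, to the diffusion with generator $L_0+L_1+L_2$, where
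\[
L_i=3\partial_i^2+\sum_{j\ne i}\cot\frac{\theta_j-\theta_i}2\,\partial_j .
\]
Hence $u(t,\theta)=\bbE_\theta[u(t-3s,\theta(s))]$ for this killed diffusion.

Let $\Xi(\theta)=\prod_{i<j}\sin^{1/3}\frac{\theta_j-\theta_i}2$. The addition formula for the cotangent gives $L_i\Xi=-\frac23\Xi$. The Doob transform by $\Xi$ has generator $3(\sum_i\partial_i^2+\nabla\log\Xi^4\cdot\nabla)$. As observed by Cardy \cite{Car}, this is Dyson's Brownian motion on the circle. Its parameter is $4/3\ge1$, so the particles do not collide \cite{CL}. Denoting its semigroup by $Q_s$, we have
\begin{equation}\label{eq:doob}
u(t,\cdot)/\Xi=e^{-2s}\,Q_s\big(u(t-3s,\cdot)/\Xi\big).
\end{equation}

Under $Q_s$, the mean $\bar\theta$ of the angles is a Brownian motion independent of the gaps. The gaps move in a triangle, with reversible measure $\varpi\propto\Xi^4$. On vectors $y$ with zero sum, the Hessian of $-\log\Xi^4$ is
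\[
\frac13\sum_{i<j}\frac{(y_i-y_j)^2}{\sin^2((\theta_j-\theta_i)/2)}\ge|y|^2 .
\]
By the Bakry--\'Emery criterion \cite{BGL}, the process of gaps has spectral gap at least $3$.

The map $\theta\mapsto(\theta_1,\theta_2,\theta_0+2\pi)-\frac{2\pi}3(1,1,1)$ fixes $\bar\theta$, permutes the gaps, and multiplies $u$ by $\bar\tau^2\ne1$. Therefore $u/\Xi$ has $\varpi$-mean zero for each value of $\bar\theta$. Also, $1/\Xi\in L^2(\varpi)$. By \eqref{eq:doob}, the norm of $u(t,\cdot)/\Xi$ in $L^2(d\bar\theta\otimes\varpi)$ is at most
\[
Ce^{-2s}\,e^{-3s}\,e^{-\alpha(t-3s)}.
\]
Since $\alpha<5/3$, this tends to $0$ as $s\to\infty$. As $u$ is continuous, $u=0$.
\end{proof}

\subsection{Induction on scales}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
Suppose that the bound fails along a sequence $(n,x)\to(1,1)$, and let $r$ be the first integer with $f(r)>r^{-\alpha}$. Up to factors of modulus one, $f(1)$ involves finitely many continuous functions of $(n,x)$, and these vanish at $(1,1)$. Since $f$ is non-increasing, $r\to\infty$. We are thus in the percolation limit, and the minimality of $r$ gives
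\begin{equation}\label{eq:growth}
\limsup r^\alpha f(\rho r)\le\rho^{-\alpha}\qquad(0<\rho\le1).
\end{equation}
In particular, \eqref{eq:H} holds. For three-mark states, set
\[
B(S)=r^\alpha\,\bbE_S[X(1,\lambda^+)].
\]
We show that $B$ has a non-zero limit satisfying the assumptions of Proposition~\ref{prop:liouville}.

\emph{Step 1: the constant mode is negligible.} Let $f^0$ be defined like $f$, but using only one-mark states and the mode $\lambda^0$. We claim that $r^\alpha f^0(\rho r)\to0$ for every fixed $\rho$.

Let $S$ be at scale $\rho r$, and peel from $\rho r$ to $\rho'r$. In Lemma~\ref{lem:null}, the factors $t$, $c_0$, $\lambda^0_j$ and $e^{-2\pi\ii\sigma J}$ tend to $1$, and $c_+\to0$. Changing the labels of $V$ also changes $\bbE_V[X(1,\lambda^0)]$ only by a factor that tends to $1$. Using Proposition~\ref{prop:arms} and \eqref{eq:growth}, we get
\begin{multline*}
r^\alpha\bbE_S[X(1,\lambda^0)]=r^\alpha\,\bbE_S\big[\bbE_V[X(1,\lambda^0)]\,;\,V\text{ has at most three marks}\big]\\
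+O\big((\rho'/\rho)^\gamma\rho'^{-\alpha}\big)+o(1).
\end{multline*}
By (M1), the first term on the right changes by $o(1)$ when $S$ is rotated by $2\pi/3$. The left side is multiplied by $\tau+o(1)$. Letting $\rho'\to0$, we see that the left side tends to $0$.

This proves the claim for unconditioned states at any scale comparable to $r$. Under a general conditioning outside $D_{\rho r}$, peel to $\rho'r$ and take absolute values in Lemma~\ref{lem:null}. Only the error term above remains, and we let $\rho'\to0$ again.

\emph{Step 2: compactness.} Let $S/r$ and $S'/r$ have the same limit $\s$, and condition on the outside of $D=D_{R(\s)r/8}$. The conditional expectation of $r^\alpha X(1,\lambda^+)$ is bounded, by \eqref{eq:growth}. On $\{\Pi=\dagger\}$ it is $o(1)$, by Step 1. Otherwise it is a function of $\Pi$ times a phase $e^{-2\pi\ii\sigma J}$, with $J$ tight as in Lemma~\ref{lem:null}. Proposition~\ref{prop:stab} gives $B(S)-B(S')\to0$, and $B(S)\to0$ if $\s$ is degenerate.

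By the Arzel\`a--Ascoli argument, along a subsequence there is a continuous function $b$ such that $B(S)\to b(\s)$ whenever $S/r\to\s$ and the domain of $\s$ lies in $\bbD$. It vanishes on degenerate states. By \eqref{eq:growth} and Koebe's theorem, $\|b\|<\infty$. Rotating the state by $2\pi/3$ increases $k$ by one, and shifting the labels decreases $j$ by one. Since $\sigma\to0$, the function $b$ has the symmetries required in Proposition~\ref{prop:liouville}.

\emph{Step 3: $b\in\cH$.} Grow leg $i$ as in Lemma~\ref{lem:loewner}. By the Markov property, $B(S)$ is the expectation of $e^{-2\pi\ii\sigma J}B(S_t)$, plus a contribution from dead states. The latter is $o(1)$ by Step 1. The integer $J$ counts the turns made by $\theta_0$ under the Loewner flow. It is tight as long as the gaps stay above a fixed $\eta$, and the contribution of the remaining event tends to $0$ with $\eta$. Lemma~\ref{lem:loewner} now gives $b(\s)=\bbE[b(\s_t^i)]$.

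\emph{Step 4: contradiction.} By Proposition~\ref{prop:liouville}, $b=0$. Take any conditioning outside $D_r$ and peel from $r$ to $\rho r$. By Lemma~\ref{lem:null}, the mode $\lambda^-$ does not appear. Therefore
\[
1<r^\alpha f(r)\le Cr^\alpha f^0(\rho r)+C\sup_V|B(V)|+\big(C\rho^\gamma+o(1)\big)\,r^\alpha f(\rho r),
\]
where $V$ ranges over three-mark states with $D_{\rho r}\subset V\subset D_{r/4}$. The first term tends to $0$ by Step 1, and the second because $b=0$. By \eqref{eq:growth}, we get $1\le C\rho^{\gamma-\alpha}$ for every small $\rho$. This is impossible, since $\gamma>\alpha$.
\end{proof}

\end{document}
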